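# Rational growth for all generating sets: the $F_2\times\mathbb Z$ dichotomy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $F_2\times\mathbb Z$, the braid groups $B_n$ with $n\ge3$, and many other groups have finite generating sets whose growth series are not rational, and even satisfy no algebraic differential equation. In each of these groups it is undecidable whether two generating sets have the same growth function. In the other direction, groups hyperbolic relative to virtually abelian subgroups have rational growth for every finite generating set. Consequently an Artin group, Coxeter group, knot group or virtually compact special group has rational growth for every finite generating set if and only if it does not contain $F_2\times\mathbb Z$.

## 1. Introduction

Generating sets are finite and symmetric. We let them contain $1$, which does not affect word length, so that $S^n$ is the ball of radius $n$. The growth series is
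$$B_S(t)=\sum_{n\ge0}\#(S^n)\,t^n,$$
and the spherical growth series is $(1-t)B_S(t)$. A finitely generated group is *panrational* if $B_S$ is rational for every $S$. We study the problem of determining which groups are panrational.

### Previous results

Hyperbolic groups (Cannon [Can], Gromov, Thurston), virtually abelian groups (Benson [Ben]) and the integer Heisenberg group (Duchin–Shapiro [DS]) are panrational. Stoll [St] proved that the five-dimensional Heisenberg group has both rational and transcendental growth series. Duchin and Shapiro list no other panrational groups, and record Stoll's example, with small variations, as the only known group with both behaviours.

Rationality for *suitable* generating sets is known much more widely. It holds for:

- Coxeter groups and right-angled Artin groups;
- braid groups (Charney [Ch]);
- the groups $G(p_1,\dots,p_n)=\langle x_1,\dots,x_n\mid x_1^{p_1}=\dots=x_n^{p_n}\rangle$ with $n,p_i\ge2$ (Gill [Gi], with an explicit formula by Fujii–Sakasai [FS]);
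- geometrically finite hyperbolic groups (Neumann–Shapiro [NS]) and, more generally, groups hyperbolic relative to virtually abelian subgroups (Antolín–Ciobanu [AC]).

To my knowledge, panrationality was undecided even for $F_2\times\mathbb Z$, $B_3$ and the figure-eight knot group, and no automatic group was known to have an irrational growth series.

### New results

A power series is *D-algebraic* if it satisfies a nonzero algebraic differential equation over $\mathbb C(t)$. Rational, algebraic and D-finite series are D-algebraic, and the D-algebraic series form a ring.

**Theorem A.** *Let $G$ be a finitely generated group of one of the following kinds.*

- *(a) There are an epimorphism $\pi$ from $G$ onto an acylindrically hyperbolic group $Q$ and an element $z\in\ker\pi$ of infinite order such that $\pi(C_G(z))$ has finite index in $Q$.*
- *(b) $G$ contains $F_2\times\mathbb Z$, and a finite-index subgroup of $G$ embeds in a right-angled Artin or Coxeter group.*
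- *(c) $G$ is an Artin group whose standard presentation is not that of a free product of free abelian groups.*
- *(d) $G$ is $\mathrm{SL}_n(\mathbb Z)$, $\mathrm{Aut}(F_n)$ or $\mathrm{Out}(F_n)$ with $n\ge6$, or $\mathrm{Sp}_{2g}(\mathbb Z)$ or the mapping class group of a closed orientable surface of genus $g$, with $g\ge3$.*

*Then the following hold.*

1. *$G$ has generating sets $S_1,S_2$, containing any prescribed finite set, such that*
$$B_{S_1}(t)-B_{S_2}(t)=2t\sum_{k\ge0}t^{2^k}.$$
*At least one of these two growth series is not D-algebraic.*
2. *No algorithm decides whether two given generating sets of $G$ have the same growth series.*

Case (a) includes $F_2\times\mathbb Z$, $F_2\times F_2$, the groups of Seifert manifolds with hyperbolic base orbifold, and all $G(p_1,\dots,p_n)$ except the virtually abelian group $G(2,2)$. Case (c) includes $B_n$ for $n\ge3$. The sets $S_1,S_2$ are explicit, but the proof does not identify one of them as having a non-D-algebraic series.

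**Theorem B.** *A finitely generated group that is hyperbolic relative to finitely many virtually abelian subgroups is panrational.*

This applies to fundamental groups of finite-volume real hyperbolic manifolds and to limit groups. In particular, all their exponential growth rates are algebraic numbers.

**Theorem C.** *Let $G$ be a finitely generated Artin group or Coxeter group, the group of a knot in $S^3$, or a virtually compact special group. The following are equivalent.*

1. *$G$ is panrational.*
2. *Every growth series of $G$ is D-algebraic.*
3. *$G$ has no subgroup isomorphic to $F_2\times\mathbb Z$.*
4. *$G$ is hyperbolic relative to finitely many virtually abelian subgroups.*

### Method

The starting point is the suitable-spread procedure of Fujii and Sakasai [FS], which goes back to Berger [Ber] and Mairesse–Mathéus [MM]. It finds geodesics by distributing a central power among the syllables that can absorb it.

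We use this idea to design generating sets. Most of our generators can absorb a factor $z^{\pm1}$ at no cost, while a few cannot. Spreading powers of $z$ shows that adding one further generator changes the balls only along words made entirely of the latter kind. We count this change exactly, without computing any growth series.

Encoding the states of an automaton by free generators is a standard device, used for cogrowth series by Garrabrant and Pak [GP]. The proof of Theorem B combines the finite-state arguments of [Can, NS] with lattice-point counting in the spirit of [Ben].

## 2. Encoding an automaton in a word metric

Write $P=\langle a,b\rangle\times\langle z\rangle\cong F_2\times\mathbb Z$. For $g\in P$, let $\chi(g)$ be the exponent sum of $a$, and let $\|g\|$ be the word length in $a,b,z$.

**Definition.** A finitely generated group $G$ is *calibrated* if it contains such a subgroup $P$ and there is a function $\ell:G\to\mathbb R$ with $\ell(gh)\le\ell(g)+\ell(h)$ for all $g,h\in G$ and
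$$\chi(g)\le\ell(g)\le\max\{|\chi(g)|,\ \|g\|/3\}\qquad(g\in P).\tag{1}$$

For example, $P$ itself is calibrated, with $\ell=\chi$. Section 3 shows that all the groups in Theorem A are calibrated.

A *$\mathbb Z$-automaton* $\mathcal A$ over a finite alphabet $\Sigma$ is a finite directed graph with sets of initial and final vertices. An edge $(p,x,k,q)$ goes from $p$ to $q$ and has a label $x\in\Sigma$ and a weight $k\in\mathbb Z$. A word is *accepted* if it labels a path of total weight $0$ from an initial vertex to a final vertex. Let $L(\mathcal A)$ be the set of accepted words.

**Theorem 2.1.** *Let $G$ be calibrated, let $X$ be a generating set, and let $\mathcal A$ be a $\mathbb Z$-automaton over $\Sigma$. There are generating sets $S_1,S_2\supseteq X$ such that*
$$B_{S_1}(t)-B_{S_2}(t)=2t^2\sum_{w\in\Sigma^*\setminus L(\mathcal A)}t^{\operatorname{len}(w)}.$$
*For fixed $G$ and $X$, these sets are computable from $\mathcal A$.*

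### The construction

Add a new letter $\diamond$ and put $\Sigma'=\Sigma\cup\{\diamond\}$. Form a graph $\Gamma_0$ by adding to $\mathcal A$ four vertices $\iota,\omega,o_1,o_2$ and the following edges:

- $(\iota,\diamond,0,q)$ for each initial vertex $q$ of $\mathcal A$;
- $(q,\diamond,0,\omega)$ for each final vertex $q$ of $\mathcal A$, and for $q=o_1$;
- $(o_j,x,0,o_j)$ for $x\in\Sigma$ and $j=1,2$;
- $(\iota,\diamond,1,o_j)$ and $(\iota,\diamond,-1,o_j)$ for $j=1,2$.

For $j=1,2$, let $\Gamma_j$ be $\Gamma_0$ together with the edge $e_j=(\iota,\diamond,0,o_j)$.

The elements $c_i=b^iab^{-i}$ are freely independent. Let $N$ be a positive integer, chosen below. Identify each $x\in\Sigma'$ with an element $c_i^N$, and assign to each vertex $p$ an element $u_p=c_ic_{i'}^{-1}$, using every index at most once. The elements $x$ and $u_p$ together form a basis of a free subgroup of $\langle a,b\rangle$. They satisfy $\chi(x)=N$ and $\chi(u_p)=0$.

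For an edge $e=(p,x,k,q)$ put
$$[e]=u_p\,x\,u_q^{-1}z^k .$$
Let $R=\{[e]:e\text{ an edge of }\Gamma_0\}$, $\sigma_j=[e_j]$ and $R^+=R\cup\{\sigma_1,\sigma_2\}$. Note that
$$\sigma_jz\in R\quad\text{and}\quad\sigma_jz^{-1}\in R.\tag{2}$$

Let $D$ consist of the elements
$$u_p\,x\,u_q^{-1}u_{q'}\,z^k\qquad\text{and}\qquad x\,u_q^{-1}z^k,$$
where $(p,x,k,q)$ is an edge of $\Gamma_1$ or $\Gamma_2$ and $q'\ne q$ is a vertex. With $Z=\{z^{-1},1,z\}$, define
$$E=X\cup\{rr'^{-1},\ r^{-1}r':r,r'\in R^+\},\qquad Y=Z\,(E\cup D\cup D^{-1})\,Z,$$
$$S_0=Y\cup R\cup R^{-1},\qquad S_j=S_0\cup\{\sigma_j^{\pm1}\}\quad(j=1,2).$$
These are symmetric generating sets containing $X$, and hence containing $1$.

There is a constant $C$, computable from $\mathcal A$ and independent of $N$, with two properties:

- elements of $R\cup ZDZ$ have $\|\cdot\|\le N+C$;
- elements of $Zrr'^{-1}Z$ and $Zr^{-1}r'Z$, for $r,r'\in R^+$, have $\|\cdot\|\le2N+C$.

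Elements of the first kind have $\chi=N$, and those of the second kind have $\chi=0$. Choose $N$ larger than $C$ and larger than a fixed integer bound for $\ell$ on $ZXZ$. Then (1) gives
$$\ell(s)<N\quad(s\in ZEZ),\qquad \ell(s^{\pm1})\le N\quad(s\in R\cup ZDZ).\tag{3}$$

**Lemma 2.2 (rigidity).** *Let $p,q$ be vertices and let $v$ be a word of length $n\ge1$ over $\Sigma'$. Then $g=u_pvu_q^{-1}$ lies in $S_0^n$ if and only if $\Gamma_0$ has a path from $p$ to $q$ with label $v$ and weight $0$.*

*Proof.* Given such a path, the product of the elements $[e]$ along it is $g$.

Conversely, let $g=s_1\cdots s_n$ with $s_i\in S_0$. Then
$$nN=\chi(g)\le\ell(g)\le\sum_i\ell(s_i).$$
By (3), no $s_i$ lies in $ZEZ$. So every $s_i$ lies in $P$ and has $\chi(s_i)=\pm N$. Since $\chi(g)=nN$, every $s_i$ lies in $R\cup ZDZ$.

Write $s_i=g_ix_ih_iz^{k_i}$, where $x_i\in\Sigma'$ and $g_i,h_i$ are words in the vertex elements. There are three possible forms:

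- (I) $s_i=[e]$ for an edge $e$ of $\Gamma_0$, and $(g_i,h_i)=(u_{p'},u_{q'}^{-1})$;
- (II) $(g_i,h_i)=(u_{p'},u_{q'}^{-1}u_{q''})$ with $q'\ne q''$;
- (III) $(g_i,h_i)=(1,u_{q'}^{-1})$.

No inverse of a letter of $\Sigma'$ occurs, so the $x_i$ cannot cancel. Comparing reduced words and powers of $z$ gives
$$x_1\cdots x_n=v,\qquad g_1=u_p,\qquad h_ig_{i+1}=1,\qquad h_n=u_q^{-1},\qquad \sum_i k_i=0.$$
No $h_i$ is trivial, so no $g_i$ is trivial. This excludes (III). Every $g_i$ is therefore a basis element, so every $h_i$ is the inverse of a basis element. This excludes (II). The displayed equations now say that the edges in (I) form the required path. ∎

**Lemma 2.3 (spreading).** *Let $j\in\{1,2\}$ and $g=s_1\cdots s_n$ with $s_i\in S_j$. If some $s_i$ lies in $Y$, then $g\in S_0^n$.*

*Proof.* For each occurrence of a letter from $Y$, fix an expression $z^\lambda yz^\mu$ with $y\in E\cup D\cup D^{-1}$ and $|\lambda|,|\mu|\le1$. The other letters form maximal runs. Each run is adjacent to a letter from $Y$, and all letters in a run commute with $z$.

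Consider one run and a sign $\epsilon=\pm1$. Multiply its successive occurrences of $\sigma_j^{\pm1}$ by $z^\epsilon,z^{-\epsilon},z^\epsilon,\dots$. By (2), all letters of the run now lie in $R\cup R^{-1}$. The value of the run is either unchanged or multiplied by $z^\epsilon$.

In the second case we compensate in an adjacent letter $z^\lambda yz^\mu$, by subtracting $\epsilon$ from the exponent that faces the run. We can choose $\epsilon$ so that this exponent stays in $\{-1,0,1\}$, and then the letter stays in $Y$.

Each exponent faces at most one run, so all the runs can be treated independently. The result is a word of length $n$ over $S_0$ with value $g$. ∎

*Proof of Theorem 2.1.* Let $g=s_1\cdots s_n\in S_j^n\setminus S_0^n$. By Lemma 2.3, no expression of $g$ as a product of $n$ elements of $S_j$ uses a letter from $Y$. Thus each $s_i$ is $[e]^{\pm1}$ for an edge $e$ of $\Gamma_j$.

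Adjacent letters have the same sign. Otherwise we could replace them by the two letters $s_is_{i+1}\in Y$ and $1$. After inverting $g$ if necessary, all signs are positive.

The corresponding edges form a path. Indeed, if $e=(p,x,k,q)$ is followed by $e'=(p',x',k',q')$ with $p'\ne q$, then
$$[e][e']=(u_pxu_q^{-1}u_{p'}z^k)\,(x'u_{q'}^{-1}z^{k'})$$
is a product of two letters from $D\subseteq Y$.

This path uses $e_j$, since $g\notin S_0^n$. No edge enters $\iota$, so $e_j$ is its first edge. Therefore $g^{\pm1}$ is one of the elements
$$u_\iota\diamond w\,u_{o_j}^{-1}\qquad(w\in\Sigma^{n-1}),\tag{4}$$
$$u_\iota\diamond w\diamond u_\omega^{-1}\qquad(w\in\Sigma^{n-2},\text{ only if }j=1).\tag{5}$$

All these elements lie in $S_j^n$, and Lemma 2.2 determines which lie in $S_0^n$. Every path in $\Gamma_0$ that starts at $\iota$ and visits $o_j$ has weight $\pm1$. So no element (4) lies in $S_0^n$, and an element (5) does so exactly when $w\in L(\mathcal A)$.

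The elements (4), (5) and their inverses are pairwise distinct. Hence, for $n\ge1$ and with $\Sigma^{-1}=\emptyset$,
$$\#S_2^n-\#S_0^n=2\,\#\Sigma^{n-1},$$
$$\#S_1^n-\#S_0^n=2\,\#\Sigma^{n-1}+2\,\#\big(\Sigma^{n-2}\setminus L(\mathcal A)\big).$$
Subtracting proves the formula. The construction is effective. ∎

**Corollary 2.4.** *Both conclusions of Theorem A hold for every calibrated group.*

*Proof.* (1) Take $\Sigma=\{x,y\}$ and call $x^{i-1}y$ a *block* of length $i$. Let $w_k$ be the product of blocks of lengths $1,2,4,\dots,2^{k-1}$, with $w_0$ empty. Then $w_k$ has length $2^k-1$.

A word differs from every $w_k$ exactly when it begins with $x$, ends with $x$, or has consecutive blocks of lengths $i,j$ with $j\ne2i$ in its block decomposition. The first two conditions are recognized by automata with all weights zero.

For the third condition, an automaton skips some whole blocks, reads two consecutive blocks in one of two modes, and skips the rest. Skipped letters have weight $0$.

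- In the first mode, each letter of the first block has weight $2$. In the second block, each $x$ has weight $0$ or $-1$, and $y$ has weight $0$. The possible totals are the integers in $[2i-j+1,\,2i]$. They include $0$ exactly when $j>2i$.
- In the second mode, each $x$ of the first block has weight $0$, $1$ or $2$, and its $y$ has weight $0$ or $1$. Each letter of the second block has weight $-1$. The possible totals are the integers in $[-j,\,2i-1-j]$. They include $0$ exactly when $j<2i$.

The disjoint union of these automata rejects exactly the words $w_k$, so Theorem 2.1 gives the stated identity. The series $\sum_k t^{2^k}$ is not D-algebraic, by a classical theorem of Moore [Mo] and Mahler [Ma]. So $B_{S_1}$ and $B_{S_2}$ cannot both be D-algebraic.

(2) In Theorem 2.1, $B_{S_1}=B_{S_2}$ if and only if $L(\mathcal A)=\Sigma^*$. This property of $\mathbb Z$-automata is undecidable (see Halava–Harju [HH]). ∎

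## 3. Proof of Theorem A

It remains to show that the groups in (a)–(d) are calibrated.

### Case (a)

We use two results. The group $Q$ contains a hyperbolically embedded subgroup $F(a_0,b_0)\times K$ with $K$ finite [DGO, Theorem 2.24]. Every quasimorphism on a hyperbolically embedded subgroup extends, up to bounded error, to a quasimorphism on the whole group [HO]. Extend the exponent sum of $a_0$ in this way to a quasimorphism $f_0$ on $Q$.

Choose $k\ge1$ such that $a_0^k,b_0^k$ have lifts $a,b\in C_G(z)$. These lifts generate a free group on which $\pi$ is injective, so $P=\langle a,b\rangle\times\langle z\rangle\cong F_2\times\mathbb Z$. A bounded modification of $(f_0\circ\pi)/k$ is a quasimorphism $f$ on $G$ with $f|_P=\chi$. Let $\Delta$ be its defect.

Give $g\in G$ the cost $|f(g)|$ if $g\in P$, and the cost $|f(g)|+2\Delta$ otherwise. Let $\ell(g)$ be the infimum of the total cost over all factorizations of $g$. Then $\ell$ is subadditive, and $\ell\le|\chi|$ on $P$.

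Merging adjacent factors from $P$ does not increase the cost. After merging, a factorization $g=g_1\cdots g_r$ with $m$ factors outside $P$ has $r\le2m+1$. Thus
$$|f(g)|\le\sum_i|f(g_i)|+2m\Delta,$$
and the right side is the total cost. Hence $\ell=|\chi|$ on $P$, which gives (1).

### Cases (b) and (c)

For a set $T$, let $\mathbb Z^{(T)}$ be the free abelian group with orthonormal basis $(\mathbf e_\tau)_{\tau\in T}$.

**Lemma 3.1.** *Let $G$ be finitely generated and let $\rho:G\to\mathbb Z^{(T)}\rtimes\mathrm{Sym}(T)$ be a homomorphism. Suppose that $\rho$ maps a subgroup $\langle a_0,b_0\rangle\times\langle z\rangle\cong F_2\times\mathbb Z$ into $\mathbb Z^{(T)}$, and that $\rho(a_0)\notin\mathbb Q\rho(z)$. Then $G$ is calibrated.*

*Proof.* Put $\zeta=\rho(z)$. Choose integers $m\ge1$ and $k$ such that $\alpha=\rho(a_0^mz^k)$ is orthogonal to $\zeta$. Then $\alpha\ne0$. Choose an integer $M>3|\alpha||\zeta|$ and set
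$$a=(a_0^mz^k)^M,\qquad b=[a_0,b_0].$$
The projections of $a,b$ to $\langle a_0,b_0\rangle$ do not commute, so $P=\langle a,b\rangle\times\langle z\rangle\cong F_2\times\mathbb Z$. For $g\in P$ we have $\rho(g)=M\chi(g)\alpha+h\zeta$ for an integer $h$ with $|h|\le\|g\|$.

Define a $\mathrm{Sym}(T)$-invariant seminorm by
$$\nu(v)=\sup_{\gamma\in\mathrm{Sym}(T)}\frac{|\langle\gamma\alpha,v\rangle|}{M|\alpha|^2}.$$
Let $\ell(g)$ be the value of $\nu$ on the translation part of $\rho(g)$. This function is subadditive.

Let $g\in P$. A permutation with $\gamma\alpha=\pm\alpha$ contributes exactly $|\chi(g)|$ to the supremum. For any other $\gamma$, the strict Cauchy–Schwarz inequality and integrality give $|\langle\gamma\alpha,\alpha\rangle|\le|\alpha|^2-1$. With $\eta=|\alpha|^{-2}$, such a $\gamma$ contributes at most
$$(1-\eta)|\chi(g)|+\eta\,\|g\|/3 .$$
This proves (1). ∎

**Case (b).** Let $\langle a_0,b_0\rangle\times\langle z\rangle\le G$ be a copy of $F_2\times\mathbb Z$. Finitely generated abelian subgroups of $G$ are retracts of finite-index subgroups [Mi, Proposition 1.5 and Corollary 1.6]. Applying this to $\langle a_0,z\rangle$ gives a finite-index subgroup $K$ and a homomorphism $\psi:K\to\mathbb Z$ with $\psi(a_0)=1$ and $\psi(z)=0$.

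Inducing $\psi$ gives a homomorphism $\rho:G\to\mathbb Z^{G/K}\rtimes\mathrm{Sym}(G/K)$. It maps the normal core of $K$ into $\mathbb Z^{G/K}$, and on this core its coordinate at the trivial coset is $\psi$. Replace $a_0,b_0,z$ by positive powers lying in the core, and apply Lemma 3.1.

**Case (c).** Let $T$ be the set of reflections of the associated Coxeter group. For a standard generator $s$, let $\bar s\in\mathrm{Sym}(T)$ be conjugation by $s$.

The assignment $s\mapsto(\mathbf e_s,\bar s)$ defines a homomorphism $\rho$. Indeed, both sides of the Artin relation for $s,s'$ have the same permutation part. Both have translation part $\sum\mathbf e_\tau$, summed over the $m_{ss'}$ reflections of the dihedral group generated by $s,s'$. Note that $\rho(s^2)=2\mathbf e_s$.

By hypothesis, one of the following occurs.

- Some $m=m_{ss'}$ satisfies $3\le m<\infty$. Put $z=(ss')^m$. It commutes with $s$ and $s'$, and $\rho(z)$ is twice the sum above.
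- The group is right-angled and its commutation graph is not a disjoint union of complete graphs. Then a generator $r$ commutes with two generators $s,s'$ having $m_{ss'}=\infty$. Put $z=r^2$.

In both cases $a_0=s^2$ and $b_0=s'^2$ freely generate a free group, by Crisp–Paris [CP]. The element $z$ has infinite order and centralizes this free group. Since the free group has trivial centre, $\langle a_0,b_0,z\rangle=\langle a_0,b_0\rangle\times\langle z\rangle$. Finally $\rho(a_0)\notin\mathbb Q\rho(z)$, so Lemma 3.1 applies.

### Case (d)

Let $\rho$ be the standard representation, or the action on first homology. There are pairwise commuting subgroups $G_1,G_2,G_3\le G$ that $\rho$ maps onto three disjoint diagonal blocks $\mathrm{SL}_2(\mathbb Z)$. For automorphism groups, use three disjoint pairs of basis elements. For mapping class groups, use three disjoint one-holed tori.

Choose $c\in G_1$ whose block is a symmetric matrix with largest eigenvalue $\lambda>1$. Choose $a_0,b\in G_2$ whose blocks freely generate a free group, and $z\in G_3$ whose block has infinite order. Put
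$$a=c^Ma_0,\qquad \ell(g)=\frac{\log\|\rho(g)\|_{\rm op}}{M\log\lambda}.$$
Then $P=\langle a,b\rangle\times\langle z\rangle\cong F_2\times\mathbb Z$, and $\ell$ is subadditive.

For $g\in P$, the first block of $\rho(g)$ has norm $\lambda^{M|\chi(g)|}$. The other blocks have norm at most $\mu^{\|g\|}$, with $\mu$ independent of $M$. Thus (1) holds for large $M$. This completes the proof of Theorem A. ∎

## 4. Proof of Theorem B

Let $G$ be hyperbolic relative to virtually abelian subgroups $H_1,\dots,H_m$. These are finitely generated [Os]. Fix any generating set $S\ni1$, with word length $|\cdot|$ and metric $d$.

We construct a finite automaton over an infinite alphabet that reads one normal form for each element and computes its $S$-length.

### Geometric input

Let $A=S\sqcup\bigsqcup_i(H_i\setminus\{1\})$, with associated word metric $\hat d\le d$. For $w\in A^*$, let $\bar w$ be its value and $w(i)$ the value of its prefix of length $i$. For $i>\operatorname{len}(w)$ put $w(i)=\bar w$. A *relative geodesic* is a $\hat d$-geodesic word.

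An occurrence of an $H_i$-letter in $w$ joins two points of a left coset of $H_i$. Two occurrences of $H_i$-letters are *connected* if their cosets agree. Call $w$ *tight* if no two of its letters are connected. Relative geodesics are tight.

We use three standard facts.

**(F1)** (Bounded coset penetration [Os, Theorem 3.23].) For every $k$ there is $\varepsilon=\varepsilon(k)\ge1$ with the following property. Let $w,w'$ be tight $(1,2)$-quasigeodesic words for $\hat d$, with $d(\bar w,\bar w')\le k$. Then:

- each vertex of either path is within $d$-distance $\varepsilon$ of a vertex of the other;
- each letter of $S$-length greater than $\varepsilon$ in either word is connected to a letter of the other;
- connected letters of $w$ and $w'$ have initial vertices within $d$-distance $\varepsilon$, and likewise terminal vertices.

**(F2)** [Hr, Lemma 8.8] For every $k$ there is $D(k)$ with the following property. If $w$ is a relative geodesic and $\gamma$ is an $S$-geodesic from $1$ to a point within $d$-distance $k$ of $\bar w$, then each $w(i)$ is within $d$-distance $D(k)$ of a vertex of $\gamma$. (The cited lemma concerns quasigeodesics with the same endpoints. Apply it to $\gamma$ extended to $\bar w$.)

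**(F3)** [DrS, Lemma 4.15] For every $k$ there is $k'$ such that an $S$-geodesic with endpoints within distance $k$ of $H_i$ stays within distance $k'$ of $H_i$.

### Definable sets and automata

Choose a finite-index free abelian subgroup $\Lambda_i\le H_i$ and representatives of its right cosets. This identifies $A$ with a subset of a finite disjoint union of lattices. Call a set or function *definable* if it is first-order definable over $(\mathbb Z,+,<)$ in these coordinates.

Definable subsets of a lattice are exactly the semilinear sets [GS]. Each is a finite disjoint union of sets $v_0+\mathbb Nv_1+\dots+\mathbb Nv_r$ with $v_1,\dots,v_r$ linearly independent [ES]. This has the following consequence.

**(F4)** If $A'\subseteq A$ and $\delta:A'\to\mathbb Z$ are definable, and every set $\{\delta\le n\}$ is finite, then $\sum_{a\in A'}t^{\delta(a)}$ is rational.

To see this, decompose the graph of $\delta$ as above. By the finiteness assumption, each of $v_1,\dots,v_r$ has positive last coordinate. Each piece therefore contributes a term $t^{n_0}/\prod_i(1-t^{n_i})$.

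**Lemma 4.1.** *For fixed $x,y\in G$, the function $a\mapsto|x^{-1}ay|$ on $A$ and the relation $x^{-1}ay=a'$ on $A^2$ are definable.*

*Proof.* The finitely many letters of $S$ do not affect definability. So consider $a=\lambda c$, where $\lambda$ ranges over $\Lambda_i$ and $c\in H_i$ is fixed.

By (F3), $|x^{-1}ay|=d(x,\lambda cy)$ can be computed in a fixed neighbourhood $\Omega$ of $H_i$ in the Cayley graph. The group $\Lambda_i$ acts freely on the vertices of $\Omega$ with finitely many orbits. Choose orbit representatives including $x$. Whenever $os=\lambda'o'$, with $o,o'$ representatives, $s\in S$ and $\lambda'\in\Lambda_i$, draw an edge from $o$ to $o'$ labelled $\lambda'$.

Paths in $\Omega$ starting at $x$ correspond to paths in this finite graph, and the sum of the labels records the $\Lambda_i$-coordinate of the endpoint. By Parikh's theorem [Pa], the set of pairs $(\lambda,n)$ for which $\Omega$ contains a path of length $n$ from $x$ to $\lambda cy$ is semilinear. The least such $n$ is therefore a definable function of $\lambda$.

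For the relation, restrict $(a,a')$ to a pair of cosets of $\Lambda_i$ and $\Lambda_j$. If $(a_0,a_0')$ is a solution, then $(\lambda a_0,\lambda'a_0')$ is a solution exactly when $x^{-1}\lambda x=\lambda'$. This condition defines a subgroup of $\Lambda_i\times\Lambda_j$, and subgroups of lattices are definable. ∎

Call a language over $A$ or $A^2$ *regular* if it is accepted by a finite automaton whose transitions are labelled by definable sets of letters. The labels of finitely many automata generate a finite Boolean algebra. Treating its atoms as letters shows that these automata can be determinized, and that regular languages are closed under Boolean operations and concatenation. They are also closed under the projection $(A^2)^*\to A^*$, because projections of definable sets are definable.

### A regular normal form

**Lemma 4.2.** *For every $k$ there is $K(k)$ such that relative geodesics $v,v'$ with $d(\bar v,\bar v')\le k$ satisfy $d(v(i),v'(i))\le K(k)$ for all $i$.*

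*Proof.* Let $\varepsilon=\varepsilon(k)$. Call step $n$ *long* if the $n$th letter of $v$ or of $v'$ has $S$-length greater than $\varepsilon$.

Such a letter is connected to a letter of the other word, say in position $n'$. Their coset has $\hat d$-diameter at most $1$ and both words are geodesic, so $n\le(n'-1)+1$ and $n'\le(n-1)+1$. Thus $n=n'$. By (F1), the two paths are $\varepsilon$-close at both ends of every long step.

We may assume that $\operatorname{len}(v)\ge\operatorname{len}(v')$ and $i\le\operatorname{len}(v)$. Choose $j\le\operatorname{len}(v')$ with $d(v(i),v'(j))\le\varepsilon$. Then $|i-j|\le\varepsilon$.

If no long step lies between times $i$ and $j$, then $d(v(i),v'(i))\le\varepsilon+\varepsilon^2$. Otherwise, moving from $i$ towards $j$, we reach an end of a long step after at most $\varepsilon$ steps, none of them long. Then $d(v(i),v'(i))\le\varepsilon+2\varepsilon^2$. ∎

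Fix a definable well-order on $A$. For example, order the finitely many lattices, and order each one first by $\ell^1$-norm and then lexicographically. Let $\mathcal N\subseteq A^*$ consist of the shortlex least representative of each element of $G$. This is a prefix-closed language of relative geodesics.

**Lemma 4.3.** *$\mathcal N$ is regular.*

*Proof.* Put $\varepsilon=\varepsilon(0)$ and $K=K(\varepsilon)$. Let $\mathcal B$ be the set of words $w$ satisfying at least one of the following conditions.

- (i) The last two letters of $w$ are $H_i$-letters for the same $i$.
- (ii) There is a word $w''$ with the same length and value as $w$, such that $d(w(i),w''(i))\le K$ for all $i$, and $w''$ contains the letter $1$ or is lexicographically smaller than $w$.

The language $\mathcal B$ is regular. For (ii), an automaton reads the pair $(w,w'')$ and stores $w(i)^{-1}w''(i)\in S^K$, together with the finite information needed for the last condition. Its transitions are definable by Lemma 4.1, and we then project to the first coordinate.

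No word of $\mathcal B$ lies in $\mathcal N$. We claim that if $v\in\mathcal N$, $a\in A$ and $w=va\notin\mathcal N$, then $w\in\mathcal B$. This gives $\mathcal N=A^*\setminus\mathcal BA^*$ and proves the lemma.

Assume that (i) fails. Since $v$ is a relative geodesic, $a$ could be connected only to the last letter of $v$, so $w$ is tight. It is also a $(1,2)$-quasigeodesic. Let $w'\in\mathcal N$ represent $\bar w$, and put $e=\operatorname{len}(w)-\operatorname{len}(w')\ge0$.

If $|a|\le\varepsilon$, let $w''$ be $w'$ followed by $e$ copies of the letter $1$. Lemma 4.2, applied to $v$ and $w'$, gives the distance bound in (ii).

If $|a|>\varepsilon$, then $a$ is connected to a letter $a'$ of $w'$. Their coset contains the endpoint of the geodesic $w'$, so $a'$ is its last letter. Write $w'=v'a'$. By (F1), $d(\bar v,\bar v')\le\varepsilon$. Put $w''=v'1^ea'$. Lemma 4.2, applied to $v$ and $v'$, gives the distance bound.

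In both cases $w''$ contains $1$ if $e>0$, and is lexicographically smaller than $w$ if $e=0$. So (ii) holds. ∎

### Computing word length

**Lemma 4.4.** *There is $r$ such that for every relative geodesic $w=a_1\cdots a_n$ there are $y_0,\dots,y_n\in S^r$ with $y_0=y_n=1$ and*
$$|\bar w|=\sum_{i=1}^n|y_{i-1}^{-1}a_iy_i|.$$

*Proof.* Let $\gamma$ be an $S$-geodesic from $1$ to $\bar w$. Put $D_0=D(0)$ and $D_1=D(D_0)$. Choose times $t_i$ with $d(\gamma(t_i),w(i))\le D_0$, taking $t_0=0$ and $t_n=|\bar w|$.

Let $i<j$. Apply (F2) to $\gamma|_{[0,t_j]}$ and $a_1\cdots a_j$. It gives $t\le t_j$ with $d(\gamma(t),w(i))\le D_1$. Since $\gamma$ is geodesic, $t_i\le t_j+D_0+D_1$.

The times $t_i'=\min_{j\ge i}t_j$ are nondecreasing, with $t_0'=0$ and $t_n'=|\bar w|$. By the previous paragraph, $d(\gamma(t_i'),w(i))\le2D_0+D_1$. Put $y_i=w(i)^{-1}\gamma(t_i')$. Then $|y_{i-1}^{-1}a_iy_i|=t_i'-t_{i-1}'$, and the sum telescopes. ∎

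A *profile* is a function $\theta:S^r\to\mathbb Z$ with $|\theta(y)|\le|y|$ for all $y$. There are finitely many profiles. Given a profile $\theta$ and a letter $a\in A$, define
$$F(y)=\min_{x\in S^r}\big(\theta(x)+|x^{-1}ay|\big),\qquad\delta(\theta,a)=F(1),\qquad\theta\cdot a=F-F(1).$$
By the triangle inequality, $\theta\cdot a$ is a profile and $\delta(\theta,a)\ge|a|-2r$. By Lemma 4.1, both depend definably on $a$.

Start with the profile $\theta_0(y)=|y|$, read $w=a_1\cdots a_n$, and add up the increments $\delta$. Unwinding the recursion shows that their sum is
$$\min\Big\{|y_0|+\sum_{i=1}^n|y_{i-1}^{-1}a_iy_i|\ :\ y_i\in S^r,\ y_n=1\Big\}.$$
This is at least $|\bar w|$ by the triangle inequality. For a relative geodesic it equals $|\bar w|$, by Lemma 4.4.

*Proof of Theorem B.* Take the product of this profile automaton with a deterministic automaton for $\mathcal N$, and delete the states that lie on no accepting path. Accepting paths correspond bijectively to elements $g\in G$, and the increments along the path for $g$ sum to $|g|$.

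For states $p,q$, let $M_{pq}$ be the sum of $t^\delta$ over all letters taking $p$ to $q$. By (F4), $M$ is a finite matrix over $\mathbb Q(t)\subset\mathbb Q((t))$.

Individual increments may be negative, so we check convergence. For each state, fix a path to it from the initial state and a path from it to a final state. Using these, any path of length $n$ extends to an accepting path. The element represented satisfies $|g|\ge\hat d(1,g)\ge n$. So the original path has total increment at least $n-C$, for a constant $C$.

It follows that $M^n\to0$ in the $t$-adic topology, and $\sum_nM^n=(I-M)^{-1}$. The spherical growth series $\sum_gt^{|g|}$ is a sum of entries of this matrix, so it is rational. ∎

## 5. Proof of Theorem C

The implication (1)⇒(2) is immediate, and (4)⇒(1) is Theorem B.

**(2)⇒(3).** Suppose that $G$ contains $F_2\times\mathbb Z$. In a free product of free abelian groups, centralizers of nontrivial elements are abelian. So if $G$ is an Artin group, Theorem A(c) applies.

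Virtually compact special groups, Coxeter groups [HW] and knot groups (Agol, Wise, Liu and Przytycki–Wise; see [PW]) have finite-index subgroups that embed in right-angled Artin groups. For these, Theorem A(b) applies. In every case (2) fails.

**(3)⇒(4).** Suppose that $G$ does not contain $F_2\times\mathbb Z$.

- If $G$ is an Artin group, the argument for case (c) in Section 3 shows that it is a free product of free abelian groups. It is hyperbolic relative to the factors.
- If $G$ is virtually compact special, the implication is a theorem of Genevois [Ge, Theorem 1.5].
- If $G$ is a Coxeter group, Caprace [Cap, Corollary D] shows that (4) holds provided any two commuting infinite standard parabolic subgroups generate a virtually abelian group. If this failed, one of the two would not be virtually abelian, and so would contain $F_2$. The other contains an element of infinite order, which would give $F_2\times\mathbb Z$.
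- If $G$ is the group of a nontrivial knot, then any Seifert piece of the JSJ decomposition is a torus knot exterior, a cable space or a composing space. The group of each contains $F_2\times\mathbb Z$. So all pieces are hyperbolic, and $G$ is hyperbolic relative to its boundary and JSJ torus subgroups by Dahmani's combination theorem [Da]. The unknot has group $\mathbb Z$. ∎

I do not know whether every finitely generated group containing $F_2\times\mathbb Z$ fails to be panrational.
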